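\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf{1}}

\title{A Duffin--Schaeffer theorem for $\mathrm{SL}(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Duffin--Schaeffer theorem for intrinsic Diophantine approximation on $\SL(2)$ and its forms over $\Q$. That is, for an arbitrary approximating function, we give a necessary and sufficient condition for almost every real point to have infinitely many rational approximations. One consequence is a sharp Khintchine theorem for $\SL_2(\Z[\frac1p])$ in $\SL_2(\R)$. We also show, without assuming the Ramanujan--Petersson conjecture, that the Diophantine exponent of Ghosh, Gorodnik, and Nevo is optimal for every form of $\SL(2)$ over a number field.
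\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

Let $B$ be a quaternion algebra over $\Q$ of discriminant $\Delta$, let $\mathcal{O}\subseteq B$ be a maximal order, and let $G$ be the algebraic group of elements of reduced norm one. The basic example is $\mathcal{O}=\Mat_2(\Z)$, for which $\Delta=1$ and $G=\SL_2$. For the Hurwitz quaternions, $G(\R)$ is the sphere $S^3$. We fix a norm $\|\cdot\|$ on $B\otimes\R$ and a Haar measure $\mu$ on $G(\R)$. The denominator $\den(\gamma)$ of $\gamma\in G(\Q)$ is the least $q\in\N$ with $q\gamma\in\mathcal{O}$; it is always coprime to $\Delta$. We write $\Gamma_q$ for the set of elements of denominator $q$.

Given a function $\psi\colon\N\to[0,\infty)$, we wish to determine the measure of
\[W(\psi)=\{g\in G(\R)\colon \|g-\gamma\|<\psi(\den(\gamma))\text{ for infinitely many }\gamma\in G(\Q)\}.\]
A fixed compact set contains $O(V(q))$ elements of $\Gamma_q$, where
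\[V(q)=q^2\varpi(q),\qquad \varpi(q)=\prod_{p\mid q}\Big(1+\frac1p\Big).\]
The Borel--Cantelli lemma therefore shows that $W(\psi)$ is a null set whenever the series
\begin{equation}\label{eq:series}
\sum_{(q,\Delta)=1}V(q)\psi(q)^3
\end{equation}
converges. The converse is an instance of Lang's problem \cite[p.~189]{La} of finding Khintchine-type theorems for homogeneous varieties.

\begin{problem}\label{prob}
Does $W(\psi)$ have full measure whenever \eqref{eq:series} diverges?
\end{problem}

Under monotonicity and regularity assumptions on $\psi$, the answer is known to be positive by the work of Kleinbock and Merrill \cite{KM} on spheres and of Fishman, Kleinbock, Merrill, and Simmons \cite[Theorem~6.3]{FKMS} on quadrics. Such assumptions rule out restrictions on the denominators. Ghosh, Gorodnik, and Nevo \cite[Theorem~1.5]{GGN2} allow denominators composed of a prescribed set of primes, at the price of a stronger divergence condition. For example, suppose that $G=\SL_2$ and that $\psi$ is nonincreasing on the powers of a prime and zero elsewhere. They then require \eqref{eq:series} to diverge with $\psi(q)^{\alpha}$ in place of $\psi(q)^3$ for some $\alpha>\frac{96}{25}$. Under the Ramanujan--Petersson conjecture, their method would allow any $\alpha>3$, but not $\alpha=3$.

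We solve Problem~\ref{prob} with no hypothesis on $\psi$.

\begin{theorem}\label{th:DS}
Let $\psi\colon\N\to[0,\infty)$ be arbitrary. The set $W(\psi)$ has measure zero if \eqref{eq:series} converges and has full measure in $G(\R)$ if \eqref{eq:series} diverges.
\end{theorem}

\begin{rem}
The corresponding statement for the approximation of real numbers by reduced fractions is the Duffin--Schaeffer conjecture. It was proved by Koukoulopoulos and Maynard \cite{KoM}, and in higher dimensions by Pollington and Vaughan \cite{PV}. We use neither result.
\end{rem}

\subsection{Application to restricted denominators}

Since $\psi$ may vanish wherever we please, Theorem~\ref{th:DS} applies to any set of denominators, however sparse.

\begin{cor}\label{cor:restricted}
Let $\mathcal{Q}\subseteq\N$ be infinite. For almost every $g\in\SL_2(\R)$, there are infinitely many $\gamma\in\SL_2(\Q)$ with $q=\den(\gamma)\in\mathcal{Q}$ and $\|g-\gamma\|<q^{-2/3}$. Moreover, for a prime $p$, the inequality
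\[\|g-\gamma\|<q^{-\frac23}(\log 2q)^{-\sigma},\qquad q=\den(\gamma),\]
has infinitely many solutions $\gamma\in\SL_2(\Z[\frac1p])$ for almost every $g$ if $\sigma\leq\frac13$, and for almost no $g$ if $\sigma>\frac13$.
\end{cor}

\begin{proof}
In the first case, infinitely many terms of \eqref{eq:series} are at least $1$. In the second, the series is comparable to $\sum_{k\geq1}k^{-3\sigma}$.
\end{proof}

For $\SL_2(\Z[\frac1p])$, the unconditional result of \cite{GGN2} gives exponents below $\frac{25}{48}$ in place of $\frac23$. We also obtain the analogue of Jarn\'{\i}k's theorem.

\begin{cor}
Let $0<s<3$. The $s$-dimensional Hausdorff measure of $W(\psi)$ is zero if $\sum_{(q,\Delta)=1}V(q)\psi(q)^s$ converges and is infinite otherwise.
\end{cor}

\begin{proof}
For the first claim, cover $W(\psi)$ by the balls that define it. For the second, we may assume that $\psi\leq V^{-1/s}$. By Theorem~\ref{th:DS}, the set $W(\psi^{s/3})$ has full measure. The claim follows from the mass transference principle \cite[Theorem~3]{BV}, applied inside a fixed ball of $G(\R)$.
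\end{proof}

\subsection{Diophantine exponents over number fields}\label{sec:intro_nf}

If we ask only for the correct exponent, we can treat arbitrary number fields and several places at once. Let $B$ be a quaternion algebra over a number field $F$, with maximal order $\mathcal{O}$ and norm one group $G$. We normalise the absolute values $|\cdot|_v$ so that the product formula holds. After fixing a basis of $B$, we let $\|x\|_v$ be the largest absolute value of a coordinate of $x\in B\otimes F_v$.

Let $w$ be a place at which $B$ splits. Let $S$ be a finite nonempty set of places such that $w\notin S$ and $S\cup\{w\}$ contains the archimedean places. By strong approximation, the group
\[\Gamma=\{\gamma\in G(F)\colon \gamma\in\mathcal{O}_v\text{ for all }v\notin S\cup\{w\}\}\]
is dense in $G_S=\prod_{v\in S}G(F_v)$. Examples are $\SL_2(\Z[\frac1p])$ and $\SL_2(\Z[\sqrt2])$ inside $\SL_2(\R)$.

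\begin{theorem}\label{th:exponent}
For almost every $g\in G_S$ and every $\eta>0$, there is an $\epsilon_0>0$ with the following property. If $(\epsilon_v)_{v\in S}\in(0,1]^S$ and $\epsilon=\prod_{v\in S}\epsilon_v<\epsilon_0$, then some $\gamma\in\Gamma$ satisfies
\[\|g_v-\gamma\|_v\leq\epsilon_v\quad\text{for all }v\in S\qquad\text{and}\qquad\|\gamma\|_w\leq\epsilon^{-\frac32-\eta}.\]
The exponent $\frac32$ cannot be lowered.
\end{theorem}

The method of Ghosh, Gorodnik, and Nevo \cite{GGN1} yields the exponent $\frac32$ when the Ramanujan--Petersson conjecture holds at $w$. With the known bounds towards this conjecture \cite{Kim,BB}, it yields $\frac{48}{25}$ in general.

\begin{rem}
Optimal exponents have previously been obtained without temperedness on symmetric spaces. Jana and Kamber \cite[Theorem~2]{JK} did so for almost every orbit of $\SL_2(\Z[\frac1p])$ in the upper half plane, and Fr\k{a}czyk, Gorodnik, and Nevo \cite{FGN} treated uniform lattices arising from quaternion algebras. The question for the group $\SL_n(\R)$ itself is listed as an open problem in \cite[Section~1.4]{JK}. Theorem~\ref{th:exponent} answers it for $n=2$.
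\end{rem}

Both theorems rest on counting rational points near the identity. An element within $\epsilon$ of the identity has trace $2+O(\epsilon^2)$, so that few traces occur. This observation goes back to Sarnak and Xue \cite{SX} in the congruence setting; see \cite{GJS} for an archimedean version. For each trace, we split the norm form along a quadratic subfield and count representations by a binary form. Such a splitting is used in \cite[Section~4.2]{AH} to count Hecke translates near a Heegner point. For Theorem~\ref{th:exponent}, the divisor bound then suffices, and we conclude by means of a spectral gap as in the work on optimal lifting of Sarnak \cite{Sa} and of Golubev and Kamber \cite{GK}.

For Theorem~\ref{th:DS}, we cannot afford to lose any unbounded factor, and two difficulties arise. First, the count for a given trace involves an Euler product resembling $L(1,\chi)$, and there may be too few traces to average it out. We show that it is large only for a sparse set of pairs of denominators. Second, rational points on $\SL_2$ cluster along cosets of unipotent subgroups. We control this clustering by discarding a small proportion of the points.

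\section{Preliminaries}

Implied constants may always depend on $B$, on $\mathcal{O}$, and on the bases and measures that we fix.

\subsection{The spectral gap}

In this subsection, $F$ is any number field. We equip $X=G(F)\backslash G(\A)$ with its invariant probability measure. Let $\Sigma$ be a set of places at which $B$ splits and let $G_\Sigma$ be the restricted product of the groups $G(F_v)\cong\SL_2(F_v)$ over $v\in\Sigma$. For a bounded set $\mathcal{D}\subseteq G_\Sigma$ of positive Haar measure, we put
\[T_{\mathcal{D}}\Phi(x)=\frac{1}{\vol(\mathcal{D})}\int_{\mathcal{D}}\Phi(xh)\,dh.\]
Our only input from the theory of automorphic forms is the following case of \cite[Theorem~4.2]{GGN1}. The value of $\theta$ plays no role.

\begin{lemma}\label{lm:gap}
There is a $\theta>0$ such that, whenever $\mathcal{D}$ is bi-invariant under the standard maximal compact subgroup of $G_\Sigma$, we have
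\[\Big\|T_{\mathcal{D}}\Phi-\int_X\Phi\Big\|_2\ll_{\Sigma}\vol(\mathcal{D})^{-\theta}\|\Phi\|_2\qquad\text{for all }\Phi\in L^2(X).\]
\end{lemma}

\subsection{Denominators and trees}

From now until Section~\ref{sec:nf}, we take $F=\Q$. Let $K=\prod_p(G(\Q_p)\cap\mathcal{O}_p)$ have measure one, and normalise $\mu$ so that $G(\Q)$ has covolume one in $G(\A)$. For $p\mid\Delta$, we have $G(\Q_p)\subseteq\mathcal{O}_p$. For $p\nmid\Delta$, the group $G(\Q_p)$ acts on the $(p+1)$-regular Bruhat--Tits tree, with $G(\Q_p)\cap\mathcal{O}_p$ the stabiliser of a vertex $o_p$. We have $p^a\parallel\den(\gamma)$ if and only if $\gamma o_p$ is at distance $2a$ from $o_p$. In particular, $\den(\gamma^{-1})=\den(\gamma)$.

The next lemma is the equidistribution of Hecke points; cf.~\cite{COU}.

\begin{lemma}\label{lm:equi}
For $\phi\in C_c(G(\R))$, we have
\[\frac{1}{V(q)}\sum_{\gamma\in\Gamma_q}\phi(\gamma)\longrightarrow\int_{G(\R)}\phi\,d\mu\]
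as $q\to\infty$ with $(q,\Delta)=1$. In particular, $\sharp(\Gamma_q\cap\Omega)\ll_\Omega V(q)$ for every compact set $\Omega\subseteq G(\R)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of the primes not dividing $\Delta$ and let $\mathcal{D}_q\subseteq G_\Sigma$ be the set of elements of denominator $q$. Counting vertices in the trees gives $\vol(\mathcal{D}_q)=V(q)$. The function $\Phi(x)=\sum_{\gamma\in G(\Q)}(\phi\otimes\one_K)(\gamma x)$ lies in $C_c(X)$ and has integral $\int\phi\,d\mu$. The average in question is $T_{\mathcal{D}_q}\Phi(1)$. The functions $T_{\mathcal{D}_q}\Phi$ are right $K$-invariant, and they are equicontinuous because $T_{\mathcal{D}_q}$ commutes with right translation by $G(\R)$. Their convergence in $L^2$, which is given by Lemma~\ref{lm:gap}, thus implies pointwise convergence.
\end{proof}

\begin{lemma}\label{lm:factor}
Let $\Omega\subseteq G(\R)$ be compact and let $\delta\in\Gamma_m$. If some $\gamma\in\Gamma_q$ satisfies $\gamma\delta\in\Gamma_r$, then $m=qr/d$ with $d\mid(q,r)^2$, and
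\[\sharp\{\gamma\in\Gamma_q\cap\Omega\colon\gamma\delta\in\Gamma_r\}\ll_\Omega d\,\frac{\varpi(qr)}{\varpi(m)}.\]
\end{lemma}

\begin{proof}
Let $p\nmid\Delta$ and let $a,b,c$ be the exponents of $p$ in $q,r,m$. The vertex $x_p=\gamma^{-1}o_p$ is at distance $2a$ from $o_p$ and at distance $2b$ from $\delta o_p$, while the segment $[o_p,\delta o_p]$ has length $2c$. Hence the path from $x_p$ to this segment has length $e=a+b-c$, where $0\leq e\leq2\min(a,b)$, and it meets the segment at distance $2a-e$ from $o_p$. This proves the first claim, with $p^e\parallel d$.

It also shows that there are at most $p^e$ choices for $x_p$, unless $c=0<e$, in which case there are $p^e(1+\frac1p)$. Finally, if $\gamma_1,\gamma_2\in\Omega$ give the same vertex $x_p$ for every $p\nmid\Delta$, then $\gamma_1\gamma_2^{-1}$ lies in the finite set $\mathcal{O}\cap\Omega\Omega^{-1}$.
\end{proof}

\subsection{Ternary quadratic forms}

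We choose a basis $1,i,j,ij$ of $B$ with $i^2=-D$, $j^2=E$, and $ij=-ji$, where $D\in\N$ and $E\in\Z\setminus\{0\}$. This is possible because, in any standard basis, one of $i^2$, $j^2$, $(ij)^2$ is negative. The reduced norm of $t+ai+bj+cij$ is
\[t^2+Da^2-E(b^2+Dc^2).\]
We fix $L\in\N$ such that every element of $L\mathcal{O}$ has integer coordinates.

Theorem~\ref{th:DS} does not depend on the choice of norm, so we take $\|\cdot\|$ to be the maximum norm in this basis. The sets
\[U(\epsilon)=\{g\in G(\R)\colon\|g-1\|<\epsilon\}\]
are then closed under inversion. For $\epsilon\leq1$, we have $\mu(U(\epsilon))\asymp\epsilon^3$ and $U(\epsilon)U(\epsilon)\subseteq U(C\epsilon)$ for a constant $C\geq1$.

We require a sharp upper bound for
\[\mathcal{R}(N,Y)=\sharp\{(a,b,c)\in\Z^3\colon|a|\leq Y,\ Da^2-E(b^2+Dc^2)=N\}.\]
We deduce it from the following case of Henriot's uniform version of the Nair--Tenenbaum theorem; see \cite[Corollary~2]{He} and the remark preceding it.

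\begin{lemma}\label{lm:henriot}
There are absolute constants $c_0,C_0>0$ such that the following holds. Let $f$ be a nonnegative multiplicative function with $f(p^\nu)\leq\nu+1$. Let $P$ be a primitive integral quadratic polynomial with distinct roots. Write $\|P\|$ for the sum of the absolute values of its coefficients, $\mathfrak{d}$ for the product of its leading coefficient and its discriminant, and $\rho(p)$ for its number of roots modulo $p$. If $x\geq c_0\|P\|^{1/3}$ and $x^{1/2}\leq y\leq x$, and if $P$ has no integer root in $(x,x+y]$, then
\[\sum_{x<n\leq x+y}f(|P(n)|)\ll y\exp\Big(\sum_{p\mid\mathfrak{d}}\frac{C_0}{p}+\sum_{\substack{p\leq x\\p\nmid\mathfrak{d}}}\frac{(f(p)-1)\rho(p)}{p}\Big).\]
\end{lemma}

For a prime $p$ and $N\in\Z$, we define
\[\chi_p(N)=\begin{cases}\left(\frac{-N}{p}\right)&\text{if }p\nmid2N,\\ C_0+1&\text{if }p\mid2N.\end{cases}\]

\begin{lemma}\label{lm:ternary}
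For $Y\geq1$ and $0<|N|\leq Y^2$, we have
\[\mathcal{R}(N,Y)\ll Y\exp\Big(\sum_{p\leq Y}\frac{\chi_p(N)}{p}\Big).\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is a large integer. Define a multiplicative function $f$ by $f(p)=1+(\frac{-D}{p})$ for $p\nmid2DE$ and $f(p^\nu)=\nu+1$ at all other prime powers. By counting ideals in $\Q(\sqrt{-D})$, we see that the equation $E(b^2+Dc^2)=n$ has at most $6f(|n|)$ solutions if $n\neq0$. It has one solution if $n=0$.

Put $a=n-3Y$, so that $2Y\leq n\leq4Y$, and consider the primitive polynomial
\[P(n)=\frac{D(n-3Y)^2-N}{(D,N)}.\]
We have $\|P\|\ll Y^2$, and $f(|Da^2-N|)\ll f(|P(n)|)$ when $P(n)\neq0$. After removing $n=2Y$ and the roots of $P$, we are left with the integers in at most three intervals $(x,x+y]$, where $y\leq2Y\leq x\leq4Y$. By the divisor bound, the removed points and the intervals with $y<x^{1/2}$ contribute $O(Y^{2/3})$. This is acceptable, since the claimed bound is $\gg Y/\log Y$.

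We apply Lemma~\ref{lm:henriot} to the remaining intervals. A prime $p\nmid2DE$ divides $\mathfrak{d}$ if and only if it divides $N$, and for $p\nmid2DEN$ we have
\[(f(p)-1)\rho(p)=\Big(\frac{-D}{p}\Big)\Big(1+\Big(\frac{DN}{p}\Big)\Big)=\Big(\frac{-D}{p}\Big)+\Big(\frac{-N}{p}\Big).\]
The partial sums of $\sum_p(\frac{-D}{p})\frac1p$ are bounded, and omitting the primes dividing $N$ changes them by at most $\sum_{p\mid N}\frac1p$. The primes that divide $2DE$ or exceed $Y$ contribute $O(1)$ to the exponent. The lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{th:DS}}

If $B$ is split, we identify $\mathcal{O}$ with $\Mat_2(\Z)$ and attach to $\gamma\in\Gamma_q$ the lattice
\[\Lambda(\gamma)=\Z^2\cap\gamma^{-1}\Z^2.\]
For $0<\kappa<1$, we call $\gamma$ \emph{$\kappa$-balanced} if every nonzero vector in $\Lambda(\gamma)$ has Euclidean length at least $\sqrt{\kappa q}$. If $B$ is a division algebra, we call every element $\kappa$-balanced. The theorem is a consequence of two propositions, in which $\Omega\subseteq G(\R)$ denotes a compact set.

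\begin{prop}\label{prop:balanced}
The number of $\gamma\in\Gamma_q\cap\Omega$ that are not $\kappa$-balanced is $O_\Omega(\kappa V(q))$.
\end{prop}

\begin{prop}\label{prop:L2}
Let $\psi\colon\N\to[0,C^{-1}]$ be supported on finitely many integers, all coprime to $\Delta$, and suppose that $\sum_qV(q)\psi(q)^3\leq2$. Then
\[\int_{G(\R)}\Big(\sum_q\sum_{\substack{\gamma\in\Gamma_q\cap\Omega\\ \kappa\textup{-balanced}}}\one_{\gamma U(\psi(q))}\Big)^2d\mu\ll_{\Omega,\kappa}1.\]
\end{prop}

We pass from these bounds to full measure by means of equidistribution, so that no zero-one law is needed. See \cite{BHV} for a general principle of this kind.

\begin{proof}[Proof of Theorem~\ref{th:DS}]
We may assume that $\psi(q)=0$ unless $(q,\Delta)=1$. The convergence case follows from Lemma~\ref{lm:equi} and the Borel--Cantelli lemma.

Suppose that \eqref{eq:series} diverges but that $W(\psi)$ does not have full measure. Then there are $q_0\in\N$ and a compact set $\mathcal{C}$ with $\mu(\mathcal{C})>0$ such that $\|g-\gamma\|\geq\psi(q)$ for all $g\in\mathcal{C}$, $q\geq q_0$, and $\gamma\in\Gamma_q$. Let $\Omega$ be a compact neighbourhood of $\mathcal{C}$. We replace $\psi$ by $\min(c\psi,V^{-1/3})$ with $c=c(\Omega)>0$ small. The series \eqref{eq:series} still diverges, its terms are at most $1$, and
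\begin{equation}\label{eq:miss}
\gamma U(\psi(q))\cap\mathcal{C}=\emptyset\qquad\text{for }q\geq q_0\text{ and }\gamma\in\Gamma_q\cap\Omega.
\end{equation}

For each large $n$, choose a finite interval $I_n\subseteq[n,\infty)$ with $1\leq\sum_{q\in I_n}V(q)\psi(q)^3\leq2$, and put
\[\Psi_n=\sum_{q\in I_n}\sum_{\gamma\in\Gamma_q\cap\Omega}\one_{\gamma U(\psi(q))},\qquad a_n=\sum_{q\in I_n}V(q)\mu(U(\psi(q)))\asymp1.\]
Given $\eta>0$, let $\phi$ be a continuous function supported in $\Omega$ such that $\one_{\mathcal{C}}\leq\phi\leq1$ and $\mu(\operatorname{supp}\phi\setminus\mathcal{C})\leq\eta$. As $\psi(q)\to0$, the uniform continuity of $\phi$ and Lemma~\ref{lm:equi} show that
\[\int\Psi_n\phi\,d\mu=a_n\int\phi\,d\mu+o(1)\geq a_n\mu(\mathcal{C})+o(1)\]
as $n\to\infty$.

On the other hand, $\Psi_n$ vanishes on $\mathcal{C}$ by \eqref{eq:miss}. We bound the contribution of the $\kappa$-balanced elements using the Cauchy--Schwarz inequality and Proposition~\ref{prop:L2}, and that of the others using Proposition~\ref{prop:balanced}. This gives
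\[\int\Psi_n\phi\,d\mu\leq O_{\Omega,\kappa}(\eta^{1/2})+O_\Omega(\kappa).\]
Letting $n\to\infty$, then $\eta\to0$, and finally $\kappa\to0$, we obtain $\mu(\mathcal{C})=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:balanced}}

We may assume that $G=\SL_2$. By the theory of elementary divisors,
\[\Gamma_q=\SL_2(\Z)\begin{pmatrix}q&0\\0&q^{-1}\end{pmatrix}\SL_2(\Z).\]
This set consists of $V(q)$ cosets $\SL_2(\Z)\gamma$, each of which has $O_\Omega(1)$ elements in $\Omega$. The lattice $\Lambda(\gamma)$ depends only on the coset. It has the form $\Z v_0+q\Z^2$ with $v_0$ primitive, and so corresponds to a point of $\mathbb{P}^1(\Z/q\Z)$. Since $\SL_2(\Z)$ acts transitively on these points, each arises from the same number of cosets.

A shortest nonzero vector of $\Lambda(\gamma)$ has the form $sv$ with $s\mid q$ and $v$ primitive. Such a vector lies in $\Z v_0+q\Z^2$ exactly when $v$ and $v_0$ define the same point of $\mathbb{P}^1(\Z/\frac qs\Z)$. For given $s$ and $v$, this happens for a proportion $s/(q\varpi(q/s))$ of the cosets. There are $O(\kappa q/s^2)$ vectors $v\in\Z^2$ with $0<|sv|<\sqrt{\kappa q}$. The proportion of cosets that are not $\kappa$-balanced is therefore
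\[\ll\kappa\sum_{s\mid q}\frac{1}{s\varpi(q/s)}=\kappa\prod_{p\mid q}\big(1+O(p^{-2})\big)\ll\kappa.\]
This proves the proposition.\qed

\subsection{Rational points near the identity}

For $m\in\N$ and $k\in\Z$, we put
\[\vartheta_p(m,k)=\chi_p\big(k(2Lm-k)\big)-\one_{p\mid m}.\]
This is bounded and depends only on $m$ and $k$ modulo $p$. For $\nu\in\N$, let $z_\nu=2^{2^\nu}$, so that $z_{\nu+1}=z_\nu^2$. We say that the pair $(m,k)$ is \emph{$\nu$-exceptional} if
\begin{equation}\label{eq:exc}
\Big|\sum_{z_\nu<p\leq z_{\nu+1}}\frac{\vartheta_p(m,k)}{p}\Big|>\frac{1}{\nu^2}.
\end{equation}
Exceptional pairs are rare in each of the two variables.

\begin{lemma}\label{lm:rare}
Let $x\geq z_\nu^5$.
\begin{enumerate}
\item[(a)] For every $m\in\N$, the pair $(m,k)$ is $\nu$-exceptional for $O(xz_\nu^{-1/2})$ integers $k$ with $|k|\leq x$.
\item[(b)] For every $n\in\N$ and $0<|k|\leq z_\nu$, the pair $(ns,k)$ is $\nu$-exceptional for $O(xz_\nu^{-1/2})$ positive integers $s\leq x$.
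\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:mean}
\sum_{k\bmod p}\vartheta_p(m,k)\ll1,\qquad\text{and}\qquad\sum_{s\bmod p}\vartheta_p(ns,k)\ll1\quad\text{if }p\nmid k.
\end{equation}
We may assume that $p\nmid2L$. If $p\mid m$ and $p\nmid k$, then $-k(2Lm-k)\equiv k^2\pmod p$, and so $\vartheta_p(m,k)=0$. This deals with the first sum when $p\mid m$ and with the second when $p\mid n$. If $p\nmid m$, the first bound follows from $\sum_{k\bmod p}(\frac{k(k-2Lm)}{p})=-1$. If $p\nmid nk$, the second follows because $s\mapsto k(2Lns-k)$ permutes the residue classes modulo $p$.

We now square the sum in \eqref{eq:exc} and sum over $k$ in case (a) or over $s$ in case (b). By \eqref{eq:mean} and the Chinese remainder theorem, the result is
\[\ll\sum_{p}\frac{x}{p^2}+\sum_{p\neq p'}\frac{1}{pp'}\Big(\frac{x}{pp'}+pp'\Big)\ll\frac{x}{z_\nu}+z_\nu^4\ll\frac{x}{z_\nu},\]
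where $p$ and $p'$ run over the primes in $(z_\nu,z_\nu^2]$. Both claims follow from Chebyshev's inequality, since $\nu^4\ll z_\nu^{1/2}$.
\end{proof}

Fix $\beta=\frac{1}{1000}$. We call $m$ \emph{$\nu$-bad} if $m\geq z_\nu^{10}$ and $(m,k)$ is $\nu$-exceptional for some $k$ with $0<|k|\leq z_\nu^\beta$. We then set
\[Z(m)=\sum_{\substack{\nu\in\N\\ m\text{ is }\nu\text{-bad}}}z_\nu^{2\beta}.\]

\begin{lemma}\label{lm:count}
For $0<\epsilon\leq1$, the number of $\delta\in\Gamma_m\cap U(\epsilon)$ of reduced trace different from $2$ is
\[\ll\varpi(m)\big(m^2\epsilon^3+m\epsilon Z(m)\big).\]
\end{lemma}

\begin{proof}
Write $Lm\delta=(Lm-k)+ai+bj+cij$. The integers $k,a,b,c$ are less than $Lm\epsilon$ in absolute value, and $k\neq0$ by the assumption on the trace. The condition that $\delta$ has norm one reads
\[Da^2-E(b^2+Dc^2)=k(2Lm-k).\]
Let $Y=C_1m\epsilon$, where the constant $C_1$ is so large that $|a|\leq Y$ and the left hand side is at most $Y^2$ in absolute value. Since $2Lm-k\geq m$, we have $|k|\leq H=Y^2/m$. We may thus assume that $H\geq1$, so that $m^{1/2}\leq Y\leq C_1m$. By Lemma~\ref{lm:ternary}, the number of $\delta$ is at most
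\begin{equation}\label{eq:traces}
\sum_{\substack{0<|k|<Lm\\ |k(2Lm-k)|\leq Y^2}}\mathcal{R}\big(k(2Lm-k),Y\big)\ll Y\varpi(m)\sum_{0<|k|\leq H}\exp\Big(\sum_{p\leq Y}\frac{\vartheta_p(m,k)}{p}\Big).
\end{equation}

Let $\mathcal{I}$ be the set of $\nu\in\N$ such that $z_\nu^{10}\leq m$ and either $z_\nu^5\leq H$ or $z_\nu^\beta\geq H$. For $\nu\in\mathcal{I}$, we have $z_{\nu+1}\leq Y$. Any other $\nu$ with $z_\nu\leq Y$ satisfies $m^{1/10}<z_\nu\leq C_1m$ or $H^{1/5}<z_\nu<H^{1/\beta}$, and there are only $O(1)$ such $\nu$. The sum of $\frac1p$ over each interval $(z_\nu,z_{\nu+1}]$ is bounded.

It follows that the sum over $p$ in \eqref{eq:traces} is $O(1)$ if $(m,k)$ is not $\nu$-exceptional for any $\nu\in\mathcal{I}$. Otherwise it is $O(\nu_0)$, where $\nu_0$ is the largest $\nu\in\mathcal{I}$ for which $(m,k)$ is $\nu$-exceptional. As $e^{O(\nu)}\ll z_\nu^\beta$, we obtain
\[\exp\Big(\sum_{p\leq Y}\frac{\vartheta_p(m,k)}{p}\Big)\ll1+\sum_{\substack{\nu\in\mathcal{I}\\(m,k)\text{ is }\nu\text{-exceptional}}}z_\nu^\beta.\]
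We sum this over $0<|k|\leq H$. By Lemma~\ref{lm:rare}(a), the indices with $z_\nu^5\leq H$ contribute $O(H)$ in total. An index with $z_\nu^\beta\geq H$ contributes only if $m$ is $\nu$-bad, and then at most $2z_\nu^{2\beta}$. Hence \eqref{eq:traces} is $\ll Y\varpi(m)(H+Z(m))$, which is the stated bound.
\end{proof}

An element $\delta\neq1$ of trace $2$ is unipotent and can occur only if $B$ is split. This is where we use the balancing condition.

\begin{lemma}\label{lm:unipotent}
Let $q,r,m\in\N$ and $\epsilon>0$. The number of unipotent $\delta\neq1$ in $\Gamma_m\cap U(\epsilon)$ that can be written as $\gamma^{-1}\gamma'$, with $\gamma\in\Gamma_q$ and with $\gamma'\in\Gamma_r$ being $\kappa$-balanced, is
\[\ll_\kappa m\epsilon\log\big(2+q\epsilon(q,r)^2\big).\]
\end{lemma}

\begin{proof}
The matrix $m(\delta-1)$ is integral, nilpotent, and nonzero. Hence
\[m(\delta-1)=u\begin{pmatrix}-v_1v_2&v_1^2\\-v_2^2&v_1v_2\end{pmatrix}\]
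for a nonzero integer $u$ and a primitive column vector $v=(v_1,v_2)^T$, and we have $|u||v|^2\ll m\epsilon$. Since $\delta v=v$, the vector $\gamma'v=\gamma v$ lies in $\frac1q\Z^2\cap\frac1r\Z^2$. Thus $(q,r)v\in\Lambda(\gamma')$, and so $|v|^2\geq\kappa r/(q,r)^2$. As $m\leq qr$, we deduce that $|u|\ll_\kappa q\epsilon(q,r)^2$. For each $u$, there are $O(m\epsilon/|u|)$ choices of $v$, and the lemma follows on summing over $u$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:L2}}

We open the square. By symmetry, it suffices to consider pairs $\gamma\in\Gamma_q$ and $\gamma'\in\Gamma_r$ with $q\leq r$. Write $\psi_-$ and $\psi_+$ for the minimum and the maximum of $\psi(q)$ and $\psi(r)$. The set $\gamma U(\psi(q))\cap\gamma'U(\psi(r))$ has measure $O(\psi_-^3)$, and it is empty unless $\delta=\gamma^{-1}\gamma'$ lies in $U(C\psi_+)$.

The pairs with $\gamma=\gamma'$ contribute $\ll_\Omega\sum_qV(q)\psi(q)^3\leq2$. We sort the other pairs according to $\delta$ and apply Lemmas~\ref{lm:factor}, \ref{lm:count}, and~\ref{lm:unipotent} with $m=qr/d$ and $\epsilon=C\psi_+$. Their contribution is then $\ll_{\Omega,\kappa}\mathcal{M}+\mathcal{E}$, where
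\begin{align*}
\mathcal{M}&=\sum_{q\leq r}\psi(q)^3\psi(r)^3q^2r^2\varpi(qr)\sum_{d\mid(q,r)^2}\frac1d,\\
\mathcal{E}&=\sum_{q\leq r}\psi_-^3\psi_+\,qr\,\varpi(qr)\sum_{d\mid(q,r)^2}\Big(Z\Big(\frac{qr}{d}\Big)+\log\big(2+q\psi_+(q,r)^2\big)\Big).
\end{align*}
The sum over $d$ in $\mathcal{M}$ is $O(\varpi((q,r)))$, and $\varpi(qr)\varpi((q,r))=\varpi(q)\varpi(r)$. Therefore
\[\mathcal{M}\ll\Big(\sum_qV(q)\psi(q)^3\Big)^2\ll1.\]

It remains to show that $\mathcal{E}\ll1$. Put $y_q=q\psi(q)$. For $q\leq r$, we have $q\psi_+\leq y_q+y_r$ and $\psi_-^3\psi_+\leq\psi(q)^{3/2}\psi(r)^{5/2}$. Call the pair $(q,r)$ \emph{$\nu$-bad} if $qr/d$ is $\nu$-bad for some divisor $d$ of $\gcd(q,r)^2$. By the divisor bound,
\begin{equation}\label{eq:E}
\mathcal{E}\ll\sum_{q\leq r}\omega(q,r)\gcd(q,r)^\beta\Big(1+\sum_{\substack{\nu\in\N\\(q,r)\text{ is }\nu\text{-bad}}}z_\nu^{2\beta}\Big),
\end{equation}
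where
\[\omega(q,r)=\frac{\varpi(qr)}{qr}\Big(\frac qr\Big)^{\frac12}h(q,r),\qquad h(q,r)=y_q^{\frac32}(1+y_q)^{\frac1{10}}\,y_r^{\frac52}(1+y_r)^{\frac1{10}}.\]

Let $Q\leq R$ be powers of two, and give the set of integer points in $[Q,2Q)\times[R,2R)$ the uniform probability measure. Set $M_Q=\sum_{Q\leq q<2Q}V(q)\psi(q)^3$, so that $\sum_QM_Q\leq2$. The mean of $y_q^3$ is at most $2M_Q$, and hence the mean of $y_q^a$ is $O(M_Q^{a/3})$ for $0<a\leq3$. Since $\frac{10}{9}(\frac52+\frac1{10})\leq3$, the $L^{10/9}$-norm of $h$ is
\[\ll M_Q^{\frac12}M_R^{\frac56}\ll(M_QM_R)^{\frac12}.\]
The $L^{20}$-norm of $\varpi(qr)\leq\varpi(q)\varpi(r)$ is bounded. By H\"older's inequality with exponents $\frac{10}{9}$, $20$, and $20$, any set $\mathcal{P}$ of at most $\lambda QR$ pairs in this box satisfies
\begin{equation}\label{eq:holder}
\sum_{(q,r)\in\mathcal{P}}\omega(q,r)\ll\lambda^{\frac1{20}}\Big(\frac QR\Big)^{\frac12}(M_QM_R)^{\frac12}.
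\end{equation}

For a power of two $J$, let $\mathcal{P}_J$ be the set of pairs in the box with $J\leq\gcd(q,r)<2J$, and let $\mathcal{P}_{J,\nu}$ be the subset of $\nu$-bad pairs. We have $\sharp\mathcal{P}_J\ll QR/J$. If $\mathcal{P}_{J,\nu}$ is nonempty, then $z_\nu^{10}\leq4R^2$, so that $2R\geq z_\nu^5$.

To count the pairs in $\mathcal{P}_{J,\nu}$, we fix $q$, the divisor $d<4J^2$, and the integer $k$ with $0<|k|\leq z_\nu^\beta$ for which $(qr/d,k)$ is $\nu$-exceptional. We may write $qr/d=ns$ with $n=q/\gcd(q,d)$, where $s$ is a positive integer less than $2R$ that determines $r$. By Lemma~\ref{lm:rare}(b), there are $O(Rz_\nu^{-1/2})$ choices of $s$. Thus $\sharp\mathcal{P}_{J,\nu}\ll J^2z_\nu^{-2/5}QR$. Combining our two bounds, we find that
\[\frac{\sharp\mathcal{P}_{J,\nu}}{QR}\ll\big(J^{-1}\big)^{\frac56}\big(J^2z_\nu^{-\frac25}\big)^{\frac16}=J^{-\frac12}z_\nu^{-\frac1{15}}.\]

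We apply \eqref{eq:holder} to the sets $\mathcal{P}_J$ and $\mathcal{P}_{J,\nu}$ and insert the result into \eqref{eq:E}. With $J$, $Q$, and $R$ running over the powers of two, this gives
\[\mathcal{E}\ll\Big(\sum_JJ^{\beta-\frac1{40}}\Big)\Big(1+\sum_{\nu\in\N}z_\nu^{2\beta-\frac1{300}}\Big)\sum_{Q\leq R}\Big(\frac QR\Big)^{\frac12}(M_Q+M_R).\]
The first two factors are finite because $\beta=\frac1{1000}$, and the last is $\ll\sum_QM_Q\leq2$. This proves Proposition~\ref{prop:L2}.\qed

\section{Proof of Theorem~\ref{th:exponent}}\label{sec:nf}

We return to the notation of Section~\ref{sec:intro_nf} and allow implied constants to depend on $F$, $S$, and $w$. The theorem does not depend on the choice of basis. We therefore use a basis $1,i,j,ij$ with $i^2=-D$, $j^2=E$, and $ij=-ji$, where $D,E\in F^\times$ and $F(i)$ is a field.

We identify $G(F_w)$ with $\SL_2(F_w)$ and write $|h|\asymp\|h\|_w$ for the operator norm of $h$, squared if $w$ is complex. It is submultiplicative and satisfies $|h^{-1}|=|h|\geq1$. The sets $\mathcal{D}_R=\{h\colon|h|\leq R\}$ have volume $\asymp R^2$ for $R\geq2$. Moreover, $h\mathcal{D}_R\cap\mathcal{D}_R$ is empty unless $|h|\leq R^2$, and
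\begin{equation}\label{eq:lens}
\vol(h\mathcal{D}_R\cap\mathcal{D}_R)\ll\frac{R^2}{|h|}.
\end{equation}
Indeed, $\log|h|$ is a constant multiple of the distance by which $h$ moves the base point of the associated tree or hyperbolic space. In such a space, two balls of radius $\rho$ whose centres are at distance $\ell$ meet inside a ball of radius $\rho-\frac\ell2+O(1)$.

For $\boldsymbol{\epsilon}=(\epsilon_v)_{v\in S}\in(0,1]^S$, we put $\epsilon=\prod_{v\in S}\epsilon_v$ and
\[U=U(\boldsymbol{\epsilon})=\{g\in G_S\colon\|g_v-1\|_v\leq\epsilon_v\text{ for all }v\in S\}.\]
This set is closed under inversion and has volume $\asymp\epsilon^3$.

\begin{lemma}\label{lm:count_nf}
For $Y\geq1$ and $\alpha>0$, we have
\[\sharp\{\delta\in\Gamma\cap UU\colon|\delta|\leq Y\}\ll_\alpha Y^\alpha(1+Y\epsilon)(1+Y\epsilon^2).\]
\end{lemma}

\begin{proof}
Write $\delta=t+ai+bj+cij$. Each of $1-t,a,b,c$ has absolute value $O(\epsilon_v)$ at $v\in S$ and $O(Y)$ at $w$. At all other places, these numbers lie in the completions of a fixed fractional ideal. We also have
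\begin{equation}\label{eq:norm}
(1-t)(1+t)=Da^2-E(b^2+Dc^2).
\end{equation}
It follows that $|1-t|_v\ll\epsilon_v^2$ for $v\in S$. This is trivial if $\epsilon_v\gg1$, and otherwise it holds because $|1+t|_v\gg1$. Recall that the number of $x\in F$ with $|x|_v\leq\rho_v$ for all $v$ is $O(1+\prod_v\rho_v)$. There are thus $O(1+Y\epsilon^2)$ choices of $t$ and $O(1+Y\epsilon)$ choices of $a$.

By \eqref{eq:norm}, these choices determine the relative norm of $\xi=b+ci\in F(i)$. If this norm vanishes, then $\xi=0$. Otherwise, we note that there is a positive integer $n\ll Y^{O(1)}$, independent of $\delta$, such that $n\xi$ is an algebraic integer all of whose conjugates are $\ll Y^{O(1)}$. The ideal generated by $n\xi$ divides a given nonzero ideal of norm $\ll Y^{O(1)}$, which leaves $O_\alpha(Y^{\alpha/2})$ possibilities for it. By Dirichlet's unit theorem, each of these ideals has $\ll(\log2Y)^{O(1)}$ generators whose conjugates are of the stated size.
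\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exponent}]
Let $X_0=\Gamma\backslash(G_S\times G(F_w))$. By strong approximation, $X_0$ is the quotient of $X$ by a compact group that commutes with $G(F_w)$. Hence Lemma~\ref{lm:gap} applies on $X_0$ with $\Sigma=\{w\}$.

Put $R=2\epsilon^{-3/2}$ and $\mathcal{F}=U\times\mathcal{D}_R$, and define $\Phi(x)=\sum_{\gamma\in\Gamma}\one_{\mathcal{F}}(\gamma x)$. Then $\int_{X_0}\Phi\asymp\epsilon^3R^2\asymp1$. Let $0<\alpha<1$. By unfolding, \eqref{eq:lens}, and Lemma~\ref{lm:count_nf}, we have
\begin{align*}
\|\Phi\|_2^2\asymp\sum_{\delta\in\Gamma}\vol(\delta\mathcal{F}\cap\mathcal{F})&\ll\sum_{\substack{\delta\in\Gamma\cap UU\\|\delta|\leq R^2}}\frac{1}{|\delta|}\\
&\ll_\alpha\sum_{Y=2^n\leq2R^2}Y^{\alpha}\Big(\frac1Y+\epsilon+Y\epsilon^3\Big)\ll_\alpha\epsilon^{-3\alpha}.
\end{align*}
Fix a small $\eta>0$, and take $\alpha=\theta\eta$ and $P=2\epsilon^{-\eta}$. Lemma~\ref{lm:gap} and Chebyshev's inequality show that the set $\mathcal{Z}\subseteq X_0$ on which $T_{\mathcal{D}_P}\Phi$ vanishes has measure
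\[\ll_\eta P^{-4\theta}\epsilon^{-3\theta\eta}\ll\epsilon^{\theta\eta}.\]

Let $\Omega\subseteq G_S$ be compact and let $g\in\Omega$. Suppose that $\Gamma(g,h)\notin\mathcal{Z}$ for some $h\in\mathcal{D}_2$. Then there are $h'\in\mathcal{D}_P$ and $\gamma\in\Gamma$ with $\gamma^{-1}g\in U$ and $\gamma^{-1}hh'\in\mathcal{D}_R$. Consequently,
\begin{equation}\label{eq:approx}
\|g_v-\gamma\|_v\ll_\Omega\epsilon_v\quad\text{for all }v\in S,\qquad|\gamma|\leq2PR=8\epsilon^{-\frac32-\eta}.
\end{equation}
The map $\Omega\times\mathcal{D}_2\to X_0$ has fibres of bounded size. The set of $g\in\Omega$ for which \eqref{eq:approx} has no solution therefore has measure $O_{\Omega,\eta}(\epsilon^{\theta\eta})$.

These measures are summable as $\boldsymbol{\epsilon}$ runs over $\{1,\frac12,\frac14,\ldots\}^S$. By the Borel--Cantelli lemma, for almost every $g\in\Omega$ the system \eqref{eq:approx} is soluble for all but finitely many such $\boldsymbol{\epsilon}$. For a general $\boldsymbol{\epsilon}$, we decrease each $\epsilon_v$ by a bounded factor and absorb the resulting constants by increasing $\eta$. The first claim follows on letting $\eta$ tend to zero along a sequence and exhausting $G_S$ by compact sets.

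Finally, since $\Gamma$ is discrete in $G_S\times G(F_w)$, a fixed compact subset of $G_S$ contains $O(Y^2)$ elements $\gamma\in\Gamma$ with $|\gamma|\leq Y$. The points of $\Omega$ that these elements approximate to precision $\boldsymbol{\epsilon}$ form a set of measure $O_\Omega(Y^2\epsilon^3)$. For $Y=\epsilon^{-3/2+\eta}$, this tends to zero with $\epsilon$. Hence the exponent $\frac32$ cannot be lowered.
\end{proof}

\end{document}
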